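# Chang's conjecture for finitely many consecutive cardinals, from supercompact cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** I study the versions of Chang's conjecture that move a finite block of consecutive cardinals down by one step. Foreman obtained the version for three cardinals from a 2-huge cardinal, and Eskew and Shioya list the version for four cardinals as open. I prove the following.

- For every $n\ge 1$, the principle $(\aleph_{n+1},\dots,\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_n,\dots,\aleph_1,\aleph_0)$ is consistent with GCH, relative to $n$ supercompact cardinals.
- In particular, two supercompact cardinals suffice for triples, and three suffice for quadruples.

The block may start at any regular cardinal below the supercompact cardinals. The forcing is a Laver preparation followed by finitely many Levy collapses. In place of huge embeddings, the proof uses the factor maps that arise from seed hulls of supercompactness embeddings.

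## 1 Introduction

This paper shows that Chang's conjecture can hold for arbitrarily long finite blocks of consecutive cardinals, and that no form of hugeness is needed for this.

Given cardinals $\lambda_n>\dots>\lambda_0$ and $\kappa_n>\dots>\kappa_0$, the relation
$$(\lambda_n,\dots,\lambda_0)\twoheadrightarrow(\kappa_n,\dots,\kappa_0)$$
says that every structure on $\lambda_n$ in a countable language has an elementary substructure $Z$ with $|Z\cap\lambda_k|=\kappa_k$ for all $k\le n$. The main result is as follows.

**Theorem 1.1.** *Let $n\ge1$. Suppose that $\rho_1>\dots>\rho_n$ are supercompact and that $2^\lambda=\lambda^+$ for all cardinals $\lambda\ge\rho_1$. Let $\kappa<\rho_n$ be an infinite regular cardinal. Then there is a $\kappa$-directed closed forcing after which $2^\lambda=\lambda^+$ for all cardinals $\lambda\ge\kappa$, and*
$$(\kappa^{+n+1},\dots,\kappa^{++},\kappa^+)\twoheadrightarrow(\kappa^{+n},\dots,\kappa^+,\kappa).$$

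Silver obtained $(\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_1,\aleph_0)$ from an $\omega_1$-Erdős cardinal. Kunen [10] gave another proof by lifting a huge embedding, and his method also applies to higher pairs. Foreman [4] extended it to triples, starting from a 2-huge cardinal; see [5] for a survey. Eskew and Shioya [3] simplified Foreman's construction under the same hypothesis, and they record the consistency of the version for quadruples as an open problem. In another direction, Hayut [8] and Eskew and Hayut [2] obtained some versions for pairs from partial supercompactness. In their results the two pairs do not overlap, as in $(\aleph_4,\aleph_3)\twoheadrightarrow(\aleph_2,\aleph_1)$. The chart at the end of this section compares Theorem 1.1 with the earlier bounds.

The method has a parallel in Perlmutter's analysis of the cardinals between supercompact and almost-huge [13]. For an embedding $j$ with critical point $\rho$, he calls $\sup\{j(f)(\rho)\mid f:\rho\to\rho\}$ the *clearance* of $j$. By collapsing a seed hull, he factors $j$ so that the clearance takes the place of $j(\rho)$. It follows that an embedding that is merely strong up to its clearance has a superstrong factor. Thus a factor of an embedding can have a much stronger form than the embedding itself.

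I work with the second factor, the inverse of the collapse of the hull. I use the language of seeds from [7] and [13].

**Definition 1.2.** Let $j:V\to M$ be elementary, and let $a\in j(I)$. The **hull** of the seed $a$ is
$$Y=\{j(f)(a)\mid f\text{ is a function on }I\}.$$
The seed induces the ultrafilter $U=\{B\subseteq I\mid a\in j(B)\}$, with ultrapower $e:V\to N$. The **factor map** is the elementary embedding $\pi:N\to M$ given by $\pi([f]_U)=j(f)(a)$. Its range is $Y$, and $\pi\circ e=j$.

$$\begin{array}{ccc} V & \xrightarrow{\quad j\quad} & M\\ {\scriptstyle e}\big\downarrow & \nearrow{\scriptstyle \pi} & \\ N & & \end{array}$$

*Figure 1: The factors of an embedding determined by a seed*

Assume GCH, and let $j$ be a $\rho^{++}$-supercompactness embedding with critical point $\rho$. The simplest seed is $a=\rho$, whose hull contains exactly the ordinals below $j(\rho)$ that define the clearance. Its factor map satisfies $\pi(\operatorname{crit}\pi)=\rho^{++}$ and $\pi[\rho^{++}]\in M$. So $\pi$ has the form of a huge embedding, although its domain is only an ultrapower. For better seeds, the factor map has the form of an $n$-huge embedding. The proof alternates between finding such seeds and lifting their factor maps through a collapse.

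Several other tools are borrowed. Master conditions are used as by Silver and Kunen. Treating the critical point as a parameter and then reflecting is the device of [8] and [2]. Generic filters over ultrapowers are familiar from Woodin's guiding generics (see [1]), and the diagonal construction that produces them here resembles the fusion arguments of Friedman and Magidor [6].

The paper is organized as follows. Section 2 defines the principle that is carried through the induction. Section 3 constructs generic filters over ultrapowers. Section 4, which depends on sections 2 and 3, shows that a suitable seed and one Levy collapse add one cardinal to the block. Section 5, which uses only the definitions from the earlier sections, produces the next seed. Section 6 combines these steps, and section 7 lists some questions.

| Principle | Earlier upper bound | This paper |
|---|---|---|
| $(\aleph_3,\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_2,\aleph_1,\aleph_0)$ | a 2-huge cardinal [4], [3] | two supercompact cardinals |
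| $(\aleph_4,\dots,\aleph_1)\twoheadrightarrow(\aleph_3,\dots,\aleph_0)$ | listed as open in [3] | three supercompact cardinals |
| $(\aleph_{n+1},\dots,\aleph_1)\twoheadrightarrow(\aleph_n,\dots,\aleph_0)$, $n>3$ | implies the previous line | $n$ supercompact cardinals |

*Figure 2: Chart of upper bounds*

## 2 Chang sets and presented models

In this section, I fix notation and define a strengthening of Chang's conjecture that is suited to an induction.

I write $f[A]$ for a pointwise image, $\operatorname{ot}$ for order type, and $P_\rho A$ for the set of subsets of $A$ of size less than $\rho$. A $\lambda$-supercompactness embedding with critical point $\rho$ is an elementary $j:V\to M$ with $j(\rho)>\lambda$ and $M^\lambda\subseteq M$. A forcing is $\nu$-closed if descending sequences of length less than $\nu$ have lower bounds. The forcing $\operatorname{Col}(\nu,\eta)$ consists of the partial functions from $\nu$ to $\eta$ of size less than $\nu$. A set $Z$ is closed under $F$ if $F(t)\in Z$ for all $t\in Z^{<\omega}$, including the empty sequence.

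**Definition 2.1.** Let $\mu$ be an infinite cardinal, let $n<\omega$, and put $\lambda=\mu^{+n+1}$. A set $Z\subseteq\lambda$ is an **$n$-Chang set over $\mu$** if $\mu+1\subseteq Z$ and $|Z\cap\mu^{+k+1}|=\mu^{+k}$ for all $k\le n$. The principle $\mathrm{CC}_n(\mu)$ says that for every $F:\lambda^{<\omega}\to\lambda$, some $n$-Chang set over $\mu$ is closed under $F$.

Chang sets contain $\omega$, so a single $F$ can code countably many Skolem functions. Hence $\mathrm{CC}_n(\mu)$ implies $(\mu^{+n+1},\dots,\mu^+)\twoheadrightarrow(\mu^{+n},\dots,\mu)$. The following preservation lemma is folklore.

**Lemma 2.2.** *Suppose that $\mathrm{CC}_n(\mu)$ holds, and that $\mathbb Q$ is $\mu^+$-c.c. and forces $|\mu|=\kappa$. Then $\mathbb Q$ forces $\mathrm{CC}_n(\kappa)$.*

*Proof.* Let $\lambda=\mu^{+n+1}$, and let $\dot F$ name a function from $\lambda^{<\omega}$ to $\lambda$. For each $t$, there are at most $\mu$ possible values of $\dot F(t)$. List them as $F'(\langle\xi\rangle^\frown t)$ for $\xi<\mu$. An $n$-Chang set over $\mu$ that is closed under $F'$ is forced to be closed under $\dot F$. In the extension, the old $\mu^{+k}$ is $\kappa^{+k}$ for every $k\ge1$, so this set is an $n$-Chang set over $\kappa$. ∎

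For the induction, I need Chang sets that come from seed hulls. The next definition records the features of a hull that will be used.

**Definition 2.3.** Let $\gamma<\nu$ be infinite cardinals, with $\nu$ regular. A model $X\prec H_{\nu^+}$ is **$\gamma$-presented** if there are $P$, $i$, $J$ and $s$ such that:

1. $P\subseteq H_{\nu^+}$ is transitive and closed under sequences of length less than $\gamma$;
2. $i:H_\nu\to P$ is elementary and fixes every ordinal $\le\gamma$;
3. $J\in H_\nu$, $s\in i(J)$, and $\operatorname{ran}(i)\cup\{s\}\subseteq X$;
4. $X\cap\nu^+=\{i(f)(s)\mid f:J\to\nu\}$.

Let $n\ge1$, $\gamma\le\mu$ and $\nu=\mu^{+n}$. The principle $\mathrm{CC}^*_n(\mu,\gamma)$ says that for every $A\subseteq H_{\nu^+}$, there is a $\gamma$-presented $X\prec(H_{\nu^+},\in,A)$ such that $X\cap\nu^+$ is an $n$-Chang set over $\mu$.

Taking $A$ to be the graph of $F$ shows that $\mathrm{CC}^*_n(\mu,\gamma)$ implies $\mathrm{CC}_n(\mu)$.

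I will use two known results. The first is the absorption property of the Levy collapse; see [1, §14].

**Lemma 2.4.** *Let $\nu\le\eta$ be cardinals, with $\nu$ regular and $\eta^{<\nu}=\eta$. If $\mathbb B$ is separative, $\nu$-closed and of size at most $\eta$, then $\operatorname{Col}(\nu,\eta)\times\mathbb B$ is forcing equivalent to $\operatorname{Col}(\nu,\eta)$.*

A cardinal $\rho$ is **indestructibly supercompact** if it is supercompact after every $\rho$-directed closed forcing, including the trivial one. This property is itself preserved by $\rho$-directed closed forcing.

**Lemma 2.5** (Laver [11])**.** *If $\rho$ is supercompact and $\kappa<\rho$ is regular, then some $\kappa$-directed closed forcing of size $\rho$ makes $\rho$ indestructibly supercompact.*

## 3 Generic filters over ultrapowers

To lift a factor map through a collapse, one needs a generic filter over its domain. The collapse in question has too many dense sets for the usual counting argument. In this section, I show that the filter exists nonetheless, provided that the universe was itself obtained by a suitable collapse.

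**Definition 3.1.** The statement $\mathrm{GCH}(\mu)$ says that $\mu^{<\mu}=\mu$ and that $2^\lambda=\lambda^+$ for all cardinals $\lambda\ge\mu$. A successor cardinal $\nu=\sigma^+$ is **prepared** if $\mathrm{GCH}(\sigma)$ holds and $V$ is a generic extension of an inner model $W$ by $\operatorname{Col}(\nu,\eta)^W$, where $\eta\ge\nu$ and $\eta^{<\nu}=\eta$ in $W$.

Note that $\mathrm{GCH}(\sigma)$ implies that $\sigma$ is regular.

**Theorem 3.2.** *Suppose that $\nu=\sigma^+$ is prepared. Let $e:V\to N$ be the ultrapower by a countably complete ultrafilter $U$ on a set $I$ of size at most $\sigma$. Let $\bar\nu<e(\sigma)$ be an infinite regular cardinal of $N$. Suppose that $x\in N$ is a subset of $e(\sigma)$ such that $|x|^N<\bar\nu$ and $x$ is closed under $e(F)$ for every $F:\sigma^{<\omega}\to\sigma$.*

*Then $V$ contains an $N$-generic filter for $\operatorname{Col}(\bar\nu,e(\nu))^N$.*

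*Proof.* Represent $x$ by $y\mapsto x_y$ and $\bar\nu$ by $y\mapsto\nu_y$. I may assume that for all $y\in I$, the cardinal $\nu_y$ is infinite and regular, $x_y\subseteq\sigma$, and $|x_y|<\nu_y<\sigma$. Since $\sigma$ is regular, each $x_y$ is bounded in $\sigma$. So after renaming the points of $I$, I may also assume that
$$I\subseteq\sigma\setminus\{0\}\quad\text{and}\quad x_y\subseteq y\ \text{ for all }y\in I.$$

*A filter on $I$.* For a countable set $\Phi$ of functions from $\sigma^{<\omega}$ to $\sigma$, let $I_\Phi$ be the set of $y\in I$ such that $x_y$ is closed under every member of $\Phi$. Let $\mathcal F$ be the filter generated by the sets $I_\Phi$. It has the following properties.

(a) $\mathcal F\subseteq U$.

(b) For each $\xi<\sigma$, the set $\{y\mid\xi\in x_y\}$ is in $\mathcal F$.

(c) If $Z_{\xi\zeta}\in\mathcal F$ for all $\xi,\zeta<\sigma$, then $\{y\mid y\in Z_{\xi\zeta}\text{ for all }\xi,\zeta\in x_y\}\in\mathcal F$.

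Property (a) follows from the hypothesis on $x$ and countable completeness. For (b), use a constant function. For (c), suppose that $\{F^m_{\xi\zeta}\mid m<\omega\}$ witnesses $Z_{\xi\zeta}\in\mathcal F$, and use functions $F^m$ with $F^m(\langle\xi,\zeta\rangle^\frown t)=F^m_{\xi\zeta}(t)$.

*A reduced product.* Let $\mathbb C_y=\operatorname{Col}(\nu_y,\nu)$, so that $y\mapsto\mathbb C_y$ represents $\operatorname{Col}(\bar\nu,e(\nu))^N$. Let $\mathbb B$ be $\prod_{y\in I}\mathbb C_y$, ordered by
$$q\le p\iff\{y\mid q(y)\supseteq p(y)\}\in\mathcal F.$$
Each $\mathbb C_y$ is separative, and hence so is $\mathbb B$, once equivalent conditions are identified.

Suppose that $\langle p_\xi\mid\xi<\delta\rangle$ is descending in $\mathbb B$, where $\delta\le\sigma$. By (c),
$$\{y\mid \langle p_\xi(y)\mid\xi\in x_y\cap\delta\rangle\text{ is a }\subseteq\text{-chain}\}\in\mathcal F.\tag{3.1}$$
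For $y$ in this set, the union of the chain is a condition in $\mathbb C_y$, because $|x_y|<\nu_y$. By (b), these unions define a lower bound for the sequence. Thus $\mathbb B$ is $\nu$-closed.

Let $W$ and $\eta$ witness that $\nu$ is prepared. The models $W$ and $V$ have the same $\sigma$-sequences of ordinals. So $\mathbb B$ belongs to $W$, where it is $\nu$-closed and has size at most $\eta^{<\nu}=\eta$. By Lemma 2.4, there are an intermediate model $W'$ and a $W'$-generic $K\subseteq\mathbb B$ with $V=W'[K]$. The properties of $\mathcal F$ and $\mathbb B$ proved above also hold in $W'$.

*Claim.* Suppose that $\Delta\in V$ is a function on $I$ such that each $\Delta(y)$ is dense in $\mathbb C_y$. Then some $q\in K$ satisfies $q(y)\in\Delta(y)$ for all $y\in I$.

To prove the claim, work in $W'$, and suppose that $p_0$ forces that $\dot\Delta$ is such a function. I build a descending sequence $\langle p_\xi\mid\xi<\sigma\rangle$ together with a condition $q$.

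At stage $\xi>0$, first take a lower bound $p'$ of the earlier conditions. If $\xi\notin I$, let $p_\xi=p'$. Now suppose that $\xi=y\in I$. Since $x_y\subseteq y$, the conditions $p_\zeta$ for $\zeta\in x_y$ are already defined. Let $r_y=\bigcup_{\zeta\in x_y}p_\zeta(y)$ if these values form a chain, and let $r_y=\emptyset$ otherwise. Then $r_y\in\mathbb C_y$. Choose $p_y\le p'$ and $q(y)\supseteq r_y$ such that
$$p_y\Vdash q(y)\in\dot\Delta(y).$$

This completes the construction. Fix $\zeta<\sigma$. If $\zeta\in x_y$ and $y$ is in the set (3.1) for the whole sequence, then $q(y)\supseteq r_y\supseteq p_\zeta(y)$. These $y$ form a set in $\mathcal F$, so $q\le p_\zeta$. Therefore $q\le p_0$, and $q$ forces that $q(y)\in\dot\Delta(y)$ for all $y\in I$. The claim follows by genericity.

By (a), the set $\{[q]_U\mid q\in K\}$ generates a filter on $\operatorname{Col}(\bar\nu,e(\nu))^N$. Every dense subset of this forcing in $N$ is represented by a function $\Delta$ as in the claim. So the filter is $N$-generic. ∎

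## 4 Chang seeds and their factor maps

In this section, I isolate the seeds that I need, and I show that their factor maps lift through a Levy collapse.

**Definition 4.1.** Suppose that $\nu=\mu^{+n}=\sigma^+$, where $n\ge0$ and $\sigma$ is regular. Let $j:V\to M$ be a $\nu^+$-supercompactness embedding with critical point at most $\sigma$. Let $I\in H_\nu$, and let $a\in j(I)$ have hull $Y$. Then $a$ is an **$n$-Chang seed over $\mu$** if:

1. $Y\cap\nu^+$ is an $n$-Chang set over $\mu$;
2. there is $x^*\in Y$ such that $x^*\subseteq j(\sigma)$, $|x^*|\le\nu$, and $x^*$ is closed under $j(F)$ for every $F:\sigma^{<\omega}\to\sigma$.

The induction begins with the seed that defines the clearance.

**Proposition 4.2.** *Suppose that $2^\rho=\rho^+$, and that $j$ is a $\rho^{++}$-supercompactness embedding with critical point $\rho$. Then $\rho$ is a $0$-Chang seed over $\rho^+$.*

*Proof.* Here $I=\sigma=\rho$ and $\mu=\nu=\rho^+$. If $w$ is a well-order of a subset of $\rho$, then $w=j(w)\cap(\rho\times\rho)\in Y$. Hence $\rho^+\subseteq Y$. Also $\rho^+\in Y$, since $\rho\in Y$. Every element of $Y\cap j(\rho)$ has the form $j(f)(\rho)$ with $f:\rho\to\rho$, so $|Y\cap\rho^{++}|\le2^\rho=\rho^+$. This proves (1). For (2), take $x^*=\rho$. ∎

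The next theorem adds one cardinal to the block.

**Theorem 4.3.** *Suppose that $n\ge0$, that $\mathrm{GCH}(\mu)$ holds, and that $\nu=\mu^{+n}$ is prepared. Let $j:V\to M$ be a $\nu^+$-supercompactness embedding with critical point $\rho\le\mu$ that has an $n$-Chang seed over $\mu$. Let $\gamma<\rho$ be an infinite cardinal.*

*Then there is a regular cardinal $\mu'$ with $\gamma<\mu'<\rho$ such that $\operatorname{Col}(\mu'^{+n+1},\nu)$ forces the following: $\mathrm{GCH}(\mu')$ holds, $\mu'^{+n+1}$ is prepared, and $\mathrm{CC}^*_{n+1}(\mu',\gamma)$ holds.*

*Proof.* Write $\nu=\sigma^+$ and $\lambda=\nu^+$. Let $a\in j(I)$ be the seed, let $Y$ and $x^*$ be as in Definition 4.1, and let $e:V\to N$ and $\pi:N\to M$ be as in Definition 1.2. Put
$$\mathbb C=\operatorname{Col}(\lambda,j(\nu))^M.$$
I will show that, over $M$, the forcing $\mathbb C$ forces $\mathrm{GCH}(\mu)$ and $\mathrm{CC}^*_{n+1}(\mu,\gamma)$. The theorem will then follow by reflection.

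The model $M$ contains all subsets of $\lambda$, and it satisfies $\mathrm{GCH}(j(\sigma))$. In $M$, the forcing $\mathbb C$ is $\lambda$-closed and has size $j(\nu)$. So it forces $\mathrm{GCH}(\mu)$, and it forces that $\lambda=\mu^{+n+1}$ and $j(\lambda)=\mu^{+n+2}$.

*The factor map.* Every function from $I$ to $\lambda$ is bounded, and $\nu^\sigma=\nu$. It follows that $e(\lambda)=\lambda$. Therefore
$$\pi(\lambda)=j(\lambda),\qquad\pi(e(\nu))=j(\nu).$$
Since $\mu+1\subseteq Y$, the map $\pi$ fixes every ordinal $\le\mu$. Moreover $\lambda=(\mu^{+n+1})^M\in Y$. Let $\bar\nu=\pi^{-1}(\lambda)$ and $x=\pi^{-1}(x^*)$.

In $M$, the cardinal $\lambda$ is regular and $|x^*|<\lambda<j(\sigma)$. So $\bar\nu$ and $x$ satisfy the hypotheses of Theorem 3.2. That theorem gives an $N$-generic filter $h\in V$ for
$$\bar{\mathbb C}=\operatorname{Col}(\bar\nu,e(\nu))^N=\pi^{-1}(\mathbb C).$$

*The lift.* In $V$, the forcing $\bar{\mathbb C}$ has size at most $\nu^\sigma=\nu$. So $\pi[h]$ is a directed set of at most $\nu$ conditions in $\mathbb C$. It belongs to $M$, and its union $m$ is a condition in $\mathbb C$. Let $C\subseteq\mathbb C$ be $V$-generic with $m\in C$. Then $\pi[h]\subseteq C$, so $\pi$ lifts to an elementary embedding
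$$\pi:N[h]\to M[C].$$

*The Chang model.* Let
$$X=\pi\big[H_\lambda^{N[h]}\big].$$
Then $X\prec H_{j(\lambda)}^{M[C]}$. I claim that $X\in M[C]$. The set $H^N_\lambda=e(H_\lambda)$ has size at most $\lambda^\sigma=\lambda$ in $V$, so $\pi[H_\lambda^N]\in M$. Since $\bar{\mathbb C}\in H^N_\lambda$, every element of $H_\lambda^{N[h]}$ has a name in $H_\lambda^N$. Hence $X$ is the set of interpretations by $C$ of the names in $\pi[H^N_\lambda]$, and the claim follows.

The ordinals of $X$ form the set $\pi[\lambda]$. This set has order type $\lambda$, and its intersection with $\lambda$ is $Y\cap\lambda$. So in $M[C]$, it is an $(n+1)$-Chang set over $\mu$.

Next, I check that $X$ is $\gamma$-presented in $M[C]$. Here $\lambda$ plays the role of the cardinal $\nu$ in Definition 2.3. Take
$$P=H^M_{j(\lambda)},\qquad i=j\restriction H_\lambda,\qquad J=I,\qquad s=a.$$
Condition (1) holds because $\mathbb C$ is $\lambda$-closed. For (2), note that $H_\lambda$ is the same in $V$, $M$ and $M[C]$, that $i\in M$ because $|H_\lambda|=\lambda$, and that $\gamma<\rho$. Condition (3) holds because $i(z)=\pi(e(z))$ for $z\in H_\lambda$, and $a=\pi([\mathrm{id}]_U)$. Finally, $e(\lambda)=\lambda$ gives
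$$\pi[\lambda]=\{j(f)(a)\mid f:I\to\lambda\},$$
which is condition (4).

Now suppose that $\mathrm{CC}^*_{n+1}(\mu,\gamma)$ fails in $M[C]$. Since $\pi$ fixes $\mu$ and $\gamma$, it also fails in $N[h]$. Let $\bar A\subseteq H_\lambda^{N[h]}$ be a counterexample there. Then $\pi(\bar A)$ is a counterexample in $M[C]$. But
$$X\prec\big(H^{M[C]}_{j(\lambda)},\in,\pi(\bar A)\big),$$
which contradicts the properties of $X$ just proved. So $\mathrm{CC}^*_{n+1}(\mu,\gamma)$ holds in $M[C]$. As $\mathbb C$ is weakly homogeneous, every condition forces this over $M$.

*Reflection.* In $M$, the cardinal $\mu$ witnesses that there is a regular $\mu'$ with $\gamma<\mu'<j(\rho)$ such that $\operatorname{Col}(\mu'^{+n+1},j(\nu))$ forces $\mathrm{GCH}(\mu')$ and $\mathrm{CC}^*_{n+1}(\mu',\gamma)$. By the elementarity of $j$, the same statement holds in $V$ with $\rho$ and $\nu$ in place of $j(\rho)$ and $j(\nu)$. For such a $\mu'$, we have $\mu'^{+n+1}<\rho\le\nu=\nu^{<\nu}$. So the collapse also makes $\mu'^{+n+1}$ prepared. ∎

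## 5 Presented models give Chang seeds

In this section, I show that the conclusion of Theorem 4.3 supplies the seed for the next application of that theorem, now for a smaller supercompact cardinal. The presentation $i$ yields a natural seed for $j\circ i$. The identity $j\circ i=j(i)\circ j$ then allows this seed to be reflected to a seed for $j$.

**Theorem 5.1.** *Suppose that $n\ge1$, that $\rho\le\mu$, and that $\mathrm{GCH}(\mu)$ and $\mathrm{CC}^*_n(\mu,\rho)$ hold. Let $\nu=\mu^{+n}$. Then every $\nu^+$-supercompactness embedding $j:V\to M$ with critical point $\rho$ has an $n$-Chang seed over $\mu$.*

*Proof.* Let $\sigma=\mu^{+n-1}$, and let
$$\mathcal U=\{B\subseteq P_\rho\nu\mid j[\nu]\in j(B)\}.$$
Since $|P_\rho\nu|=\nu$, the measure $\mathcal U$ is a subset of $H_{\nu^+}$. Choose a $\rho$-presented model $X\prec(H_{\nu^+},\in,\mathcal U)$ such that $X\cap\nu^+$ is an $n$-Chang set over $\mu$. Fix $P$, $i$, $J$ and $s$ as in Definition 2.3.

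Let $\eta=i(\sigma)$. The cardinal $\nu$ is definable in $H_{\nu^+}$, so $\nu\in X$, and hence $\nu\in P$ by condition (4). In $P$, every set has size at most $\eta$. Therefore $|\eta|=\nu$. As $\eta\in X$, there is a bijection $u:\nu\to\eta$ in $X$. Note also that $\rho=i(\rho)\in X$.

Let $I=J\times P_\rho\sigma$. Then $I\in H_\nu$, because $\sigma^{<\rho}=\sigma$. By the closure of $P$, we have $i(I)=i(J)\times P_\rho\eta$. So the pair
$$b=(j(s),j[\eta])$$
belongs to $j(i(I))$.

*Finding the seed.* I claim that there is $a\in j(I)$ such that
$$j(f)(a)=j(i(f))(b)\quad\text{for every }f:I\to\rho.\tag{5.1}$$

There are at most $2^\sigma=\nu$ such functions. List them as $\langle f_\xi\mid\xi<\nu\rangle$, and put
$$\vec g=\langle j(f_\xi)\mid\xi<\nu\rangle,\qquad\vec v=\langle j(i(f_\xi))(b)\mid\xi<\nu\rangle.$$
Each term of $\vec v$ is an ordinal below $j(\rho)$. By the closure of $M$, both sequences belong to $M$, and hence to $H^M_{j(\nu)}=j(H_\nu)$.

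The map $j(i):j(H_\nu)\to j(P)$ is elementary, and it fixes all ordinals $\le j(\rho)$. Since $\nu<j(\rho)$, it acts on both sequences term by term. Thus
$$j(i)(\vec v)=\vec v,\qquad j(i)(\vec g)=\langle j(i(f_\xi))\mid\xi<\nu\rangle,\qquad j(i)(j(I))=j(i(I)).$$
So in $j(P)$, the pair $b$ witnesses that there is $z\in j(i)(j(I))$ such that $j(i)(\vec g)_\xi(z)=j(i)(\vec v)_\xi$ for all $\xi<\nu$. By the elementarity of $j(i)$, there is $a\in j(I)$ such that $\vec g_\xi(a)=\vec v_\xi$ for all $\xi<\nu$. This proves (5.1).

Let $Y$ be the hull of $a$. Every element of $Y\cap j(\rho)$ has the form $j(f)(a)$ with $f:I\to\rho$, so it is computed by (5.1). I will show that $Y\cap\nu^+=X\cap\nu^+$.

*The inclusion $Y\cap\nu^+\subseteq X$.* Let $\xi=j(i(f))(b)<\nu^+$, where $f:I\to\rho$. Define $g$ on $P_\rho\nu$ by
$$g(z)=i(f)(s,u[z]).$$
All the parameters of this definition are in $X$, so $g\in X$. Moreover $j(g)(j[\nu])=\xi$.

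For a well-order $w$ of a subset of $\nu$, we have $\operatorname{ot}(j(w)\restriction j[\nu])=\operatorname{ot}(w)$. Hence
$$\operatorname{ot}(w)=\xi\iff\{z\in P_\rho\nu\mid g(z)=\operatorname{ot}(w\restriction z)\}\in\mathcal U.$$
Since $\xi<\nu^+$, some $w$ has order type $\xi$. So $\xi$ is definable in $(H_{\nu^+},\in,\mathcal U)$ from $g$, and therefore $\xi\in X$.

*The inclusion $X\cap\nu^+\subseteq Y$.* Let $\xi=i(f)(s)$, where $f:J\to\nu$. For each $y\in J$, choose a well-order $w_y$ of a subset of $\sigma$ with order type $f(y)$. Define $f':I\to\rho$ by
$$f'(y,z)=\operatorname{ot}(w_y\restriction z).$$
Let $w=i(\langle w_y\mid y\in J\rangle)(s)$. Then $w$ is a well-order of a subset of $\eta$ with order type $\xi$, and $i(f')(s,z)=\operatorname{ot}(w\restriction z)$ for all $z\in P_\rho\eta$. By (5.1),
$$j(f')(a)=j(i(f'))(b)=\operatorname{ot}(j(w)\restriction j[\eta])=\xi.$$
So $\xi\in Y$. This establishes clause (1) of Definition 4.1.

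*The set $x^*$.* Let $x^*$ be the second coordinate of $a$. Then $x^*\in Y$ and $x^*\subseteq j(\sigma)$. Applying (5.1) to the function $(y,z)\mapsto\operatorname{ot}(z)$ gives $\operatorname{ot}(x^*)=\eta$, so $|x^*|=\nu$.

Given $F:\sigma^{<\omega}\to\sigma$, apply (5.1) to the characteristic function of the set
$$\{(y,z)\in I\mid z\text{ is closed under }F\}.$$
The set $j[\eta]$ is closed under $j(i(F))$, so $x^*$ is closed under $j(F)$. This establishes clause (2). ∎

## 6 Chang's conjecture for finite blocks

I now put the two steps together. The supercompact cardinals are used in decreasing order, and each is collapsed once it has been used.

*Proof of Theorem 1.1.* Put $\rho_{n+1}=\kappa$. Apply Lemma 2.5 to $\rho_n,\rho_{n-1},\dots,\rho_1$ in turn, using a $\rho_{k+1}$-directed closed forcing for $\rho_k$. Each of these forcings preserves the indestructibility of the smaller cardinals. It also preserves the supercompactness of the larger ones, by the Levy–Solovay theorem. The whole preparation has size $\rho_1$, so $\mathrm{GCH}(\rho_1)$ still holds.

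Next, force with $\operatorname{Col}(\rho_1^+,\rho_1^+)$, and call the resulting model $W_0$. In $W_0$, all of $\rho_1,\dots,\rho_n$ are indestructibly supercompact, and $\rho_1^+$ is prepared.

For $k=1,\dots,n$, I define a generic extension $W_k$ of $W_{k-1}$ and a cardinal $\mu_k>\rho_{k+1}$ such that the following hold in $W_k$.

1. $\mathrm{GCH}(\mu_k)$ holds, and $\mu_k^{+k}$ is prepared.
2. $\mathrm{CC}^*_k(\mu_k,\rho_{k+1})$ holds.
3. The cardinals $\rho_l$ with $k<l\le n$ are indestructibly supercompact.

For $k=1$, take a $\rho_1^{++}$-supercompactness embedding of $W_0$ with critical point $\rho_1$. By Proposition 4.2, it has a $0$-Chang seed over $\rho_1^+$. Theorem 4.3, with $\gamma=\rho_2$, gives $\mu_1$ and a Levy collapse that forces (1) and (2). This collapse is $\mu_1$-directed closed, so it preserves (3).

Now suppose that $W_k$ is defined, where $1\le k<n$. In $W_k$, take a $\mu_k^{+k+1}$-supercompactness embedding with critical point $\rho_{k+1}$. By Theorem 5.1, it has a $k$-Chang seed over $\mu_k$. Theorem 4.3, with $\gamma=\rho_{k+2}$, gives $\mu_{k+1}$ and a Levy collapse that forces (1) and (2) for $k+1$. As before, (3) is preserved.

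The model $W_n$ satisfies $\mathrm{CC}_n(\mu_n)$ and $\mathrm{GCH}(\mu_n)$. Finally, force with $\operatorname{Col}(\kappa,\mu_n)$, which has size $\mu_n$. In the extension, $2^\lambda=\lambda^+$ for all cardinals $\lambda\ge\kappa$, and $\mathrm{CC}_n(\kappa)$ holds by Lemma 2.2. Every forcing used was $\kappa$-directed closed, so their iteration is as well. ∎

Some corollaries follow.

**Corollary 6.1.** *Let $n\ge1$ and $m\ge0$. If ZFC with $n$ supercompact cardinals is consistent, then so is ZFC + GCH together with*
$$(\aleph_{m+n+1},\dots,\aleph_{m+1})\twoheadrightarrow(\aleph_{m+n},\dots,\aleph_m).$$

*Proof.* GCH can be forced while preserving all supercompact cardinals [12]. Apply Theorem 1.1 with $\kappa=\aleph_m$. The forcing adds no bounded subsets of $\kappa$, so GCH also holds below $\kappa$. ∎

**Corollary 6.2.** *If ZFC with infinitely many supercompact cardinals is consistent, then so is ZFC + GCH together with the scheme consisting of all the statements $(\aleph_{n+1},\dots,\aleph_1)\twoheadrightarrow(\aleph_n,\dots,\aleph_0)$.*

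*Proof.* Each statement of the scheme implies the earlier ones. Apply Corollary 6.1 and the compactness theorem. ∎

An extendible cardinal is a limit of supercompact cardinals (see [9, §23]). So the hypotheses of both corollaries are weaker than an extendible cardinal. In the hierarchy of [13], they lie below the Vopěnka cardinals, and hence below the high-jump and almost-huge cardinals.

One more supercompact cardinal allows the block to start at $\aleph_\omega$.

**Corollary 6.3.** *If ZFC with $n+1$ supercompact cardinals is consistent, then so is ZFC together with*
$$(\aleph_{\omega+n+1},\dots,\aleph_{\omega+1})\twoheadrightarrow(\aleph_{\omega+n},\dots,\aleph_\omega).$$

*Proof.* Start with GCH, and make the least of the supercompact cardinals, $\kappa$, indestructible. The proof of Theorem 1.1 gives an extension in which $\kappa$ is still measurable, $2^\kappa=\kappa^+$, and $\mathrm{CC}_n(\kappa)$ holds. For a measurable $\kappa$ with $2^\kappa=\kappa^+$, Prikry forcing with interleaved collapses is a $\kappa^+$-c.c. forcing that makes $\kappa=\aleph_\omega$; see [2, §3]. Now apply Lemma 2.2. ∎

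## 7 Ideas for further research

The number of supercompact cardinals in Theorem 1.1 grows with the length of the block. The reason is that Theorem 5.1 needs the critical point of the new embedding to be fixed by the presentation, which comes from the previous embedding.

**Question 7.1.** Does a single supercompact cardinal suffice for the consistency of $\mathrm{CC}_n(\aleph_0)$ for every $n$?

A wide gap remains below the new upper bounds. For example, GCH together with $\mathrm{CC}_3(\aleph_0)$ implies $(\aleph_4,\aleph_3)\twoheadrightarrow(\aleph_3,\aleph_2)$, and so by a theorem of Schindler [14] it gives an inner model with a strong cardinal.

**Question 7.2.** Does the consistency strength of $\mathrm{CC}_n(\aleph_0)$ increase strictly with $n$?

Finally, the critical points in the construction decrease, so it cannot be continued for infinitely many steps.

**Question 7.3.** Is an extendible cardinal, or a Vopěnka cardinal, enough to produce a model in which every structure on $\aleph_\omega$ in a countable language has an elementary substructure $Z$ with $|Z\cap\aleph_{k+1}|=\aleph_k$ for all $k<\omega$?
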